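\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\newcommand{\Sym}{\mathop{\mathrm{Sym}}}
\newcommand{\Aut}{\mathop{\mathrm{Aut}}}
\newcommand{\rank}{\mathop{\mathrm{rank}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{example}[prop]{Example}
\newtheorem{lemma}[prop]{Lemma}

\begin{document}

\title[Sims conjecture for association schemes]{A generalization of Sims conjecture to association schemes: small valencies force a group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that association schemes with small valencies come from permutation groups. A primitive scheme on $n$ points with largest valency $k$ is the scheme of orbitals of a primitive group as soon as $n>k^{6k^3}$. An arbitrary scheme with largest valency $k$ is, modulo blocks of size bounded in terms of $k$, the scheme of orbitals of a transitive group with point stabilizers of order at most $k$. No commutativity or further regularity is assumed. In particular, Babai's combinatorial form of Sims conjecture holds whenever $n>k^{6k^3}$.

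We also solve the corresponding problem for multiplicities. If a primitive scheme has a non-principal multiplicity $m$, then all its valencies are bounded in terms of $m$ and, with finitely many exceptions for each $m$, it is the scheme of an affine group of dimension at most $m$.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a transitive permutation group on a finite set $\Omega$. The orbits of $G$ on $\Omega\times\Omega$ are its \textbf{\em orbitals}. Each orbital is a regular digraph, and the valencies of these digraphs are the \textbf{\em subdegrees} of $G$. In a primitive group, one small subdegree forces all the others to be small. This follows from a conjecture of Sims, proved by Cameron, Praeger, Saxl and Seitz~\cite{CPSS} with the classification of the finite simple groups (see also~\cite{PT}).

\begin{thrm}[Sims conjecture]\label{thrm:sims}
For a suitable function $f$, every finite primitive group $G$ having a subdegree $d>1$ satisfies $|G_\alpha|\le f(d)$.
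\end{thrm}

Spiga~\cite{Spiga} has proposed a refinement, in which a two point stabilizer is to be bounded in terms of the group it induces on a suborbit. In this paper we extend Theorem~\ref{thrm:sims} in another direction: we keep the numerical regularity of the orbitals, but we do not assume that there is a group.

An \textbf{\em association scheme} (a \textbf{\em scheme} for short, also called a homogeneous coherent configuration) is a pair $\X=(\Omega,S)$, where $\Omega$ is a finite set and $S$ is a partition of $\Omega\times\Omega$ into \textbf{\em basis relations} with the following properties. The diagonal belongs to $S$; the transpose $s^*$ of each $s\in S$ belongs to $S$; and, for $r,s,t\in S$, the \textbf{\em intersection number}
$$c_{rs}^t:=|\{\gamma\in\Omega\mid (\alpha,\gamma)\in r,\ (\gamma,\beta)\in s\}|$$
does not depend on the choice of $(\alpha,\beta)\in t$. Each $s\in S$ is a digraph with constant in- and out-valency $k_s$. Throughout, $n:=|\Omega|$ is the \textbf{\em degree} and $k:=\max_s k_s$ is the \textbf{\em largest valency}.

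A \textbf{\em block system} of $\X$ is an equivalence relation on $\Omega$ which is a union of basis relations. Its classes have equal size and carry a \textbf{\em quotient scheme}~\cite{Z}. The scheme is \textbf{\em primitive} if $n>1$ and it has only the two trivial block systems. We write $\Aut(\X)$ for the group of permutations of $\Omega$ preserving every basis relation, and we say that $\X$ is \textbf{\em Schurian} if its basis relations are the orbitals of $\Aut(\X)$. Finally, $\X$ is \textbf{\em separable} if every bijection from $S$ to the basis relations of another scheme which preserves the intersection numbers is induced by a bijection of the points.

The following analogue of Sims conjecture is attributed to Babai~\cite{Babai}; see the survey~\cite{EP}.

\begin{conj}\label{conj:babai}
For a suitable function $g$, every primitive scheme having a valency $d>1$ satisfies $k\le g(d)$.
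\end{conj}

The difficulty is that a scheme need not have any symmetry at all. Our main result shows that symmetry is forced when the valencies are small.

\begin{thrm}\label{thrm:primitive}
Let $\X$ be a primitive scheme of degree $n$ and largest valency $k$. If $n>k^{6k^3}$, then $\X$ is Schurian and separable, and the point stabilizers in $\Aut(\X)$ have order $k$.
\end{thrm}

Thus, for each $k$, only finitely many primitive schemes with valencies at most $k$ fail to come from a group.

\begin{cor}\label{cor:babai}
Let $f$ be as in Theorem~$\ref{thrm:sims}$. If a primitive scheme has a valency $d>1$, then $k\le f(d)$ or $n\le k^{6k^3}$.
\end{cor}

Theorem~\ref{thrm:primitive} is false without primitivity, see Example~\ref{ex:product}. However, the failure is confined to blocks of bounded size.

\begin{thrm}\label{thrm:general}
There is a function $h$ with the following property. Every scheme with largest valency $k$ has a block system, with classes of size at most $h(k)$, whose quotient scheme is Schurian and separable and has an automorphism group with point stabilizers of order at most $k$.
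\end{thrm}

When the scheme is Schurian to begin with, this is the finite case of the theorem of Schlichting~\cite{Sch} and of Bergman and Lenstra~\cite{BL} on groups with bounded subdegrees.

Our last result concerns the parameters dual to the valencies. The adjacency matrices of the basis relations span a semisimple algebra. The \textbf{\em multiplicities} of $\X$ are the multiplicities in $\mathbb{C}^\Omega$ of the irreducible modules of this algebra, and the constant functions form the \textbf{\em principal} module. For a Schurian scheme, the multiplicities are the degrees of the irreducible constituents of the permutation character. The next theorem may therefore be read as Jordan's theorem on finite linear groups for primitive schemes. It has no hypothesis relating $n$ and $k$.

\begin{thrm}\label{thrm:mult}
Let $\X$ be a primitive scheme having a non-principal multiplicity $m$. Then $k\le 9^{m^4}$. Moreover, with finitely many exceptions for each $m$, $\X$ is the scheme of orbitals of an affine primitive group $\mathbb{F}_p^a\rtimes H$, where $a\le m$ and $H$ is isomorphic to a transitive subgroup of $\Sym(m)$. If $m$ is odd, then only finitely many such schemes have all their basis relations symmetric.
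\end{thrm}

Schurity theorems for small valencies were known for special classes of schemes: quasi-thin schemes, that is, $k\le 2$~\cite{MP2}, pseudocyclic schemes~\cite{MP1}, schemes modelled on TI-subgroups~\cite{CP} and certain two-valenced schemes~\cite{HKP}. The general tool which emerged from this work is a criterion of Ponomarenko~\cite{Pon}. It requires an upper bound on the indistinguishing number, a combinatorial substitute for the fixity of a permutation group. Our main new ingredient, Lemma~\ref{lemma:geodesic}, limits this parameter in every scheme. Finiteness theorems for a given multiplicity were known for distance-regular graphs (Godsil~\cite{Godsil}), for $Q$-polynomial schemes (Martin and Williford~\cite{MW}) and for primitive symmetric schemes with $m=3$ (Bannai and Bannai~\cite{BB}). To our knowledge, Theorems~\ref{thrm:primitive},~\ref{thrm:general} and~\ref{thrm:mult} are new. Their proofs do not use the classification of the finite simple groups.

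We do not prove Conjecture~\ref{conj:babai} in full: the range $n\le k^{6k^3}$ remains open. That range requires other ideas, since for distance-regular graphs the conjecture is essentially the Bannai--Ito conjecture, whose proof~\cite{BDKM} depends on the arithmetic of eigenvalues.

\section{Basic results}

\subsection{Relations between Sims conjecture and Conjecture~\ref{conj:babai}}
The corollary is the only place where we use Theorem~\ref{thrm:sims}.

\begin{proof}[Proof of Corollary~$\ref{cor:babai}$ from Theorem~$\ref{thrm:primitive}$]
Suppose that $n>k^{6k^3}$ and let $G:=\Aut(\X)$. The orbitals of $G$ are the basis relations of $\X$. Hence $G$ is primitive and $d$ is one of its subdegrees. Therefore $k=|G_\alpha|\le f(d)$.
\end{proof}

\subsection{Cells and indistinguishable points}
Let $\X=(\Omega,S)$ be a scheme. We write $r(\alpha,\beta)$ for the basis relation containing $(\alpha,\beta)$. For relations $R,R'$ on $\Omega$, we set $\alpha R:=\{\beta\mid(\alpha,\beta)\in R\}$ and we write $R\circ R'$ for the composition, with $R$ applied first. For $r,s\in S$, the relation $r\circ s$ is the union of those $t\in S$ with $c_{rs}^t>0$. The connected components of a basis relation are strongly connected, because in- and out-valencies agree, and they form a block system. So, in a primitive scheme, every non-diagonal basis relation is strongly connected.

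The sets $\zeta r$, with $r\in S$, are the \textbf{\em $\zeta$-cells}. They partition $\Omega$ and have size at most $k$. Set
$$I(\alpha,\beta):=\{\zeta\in\Omega\mid r(\zeta,\alpha)=r(\zeta,\beta)\}.$$
The number $|I(\alpha,\beta)|=\sum_{r\in S}c_{r^*r}^{r(\alpha,\beta)}$ depends only on $r(\alpha,\beta)$. Its maximum over the pairs $\alpha\ne\beta$ is the \textbf{\em indistinguishing number} $c$ of $\X$; we put $c:=0$ if $n=1$.

\begin{lemma}\label{lemma:basic}
Let $\alpha,\beta,\gamma,\zeta\in\Omega$ and let $t\in S$.
\begin{description}
\item[(i)] If $\zeta\in I(\alpha,\beta)$, then there is a point $\delta$ with $r(\delta,\beta)=r(\gamma,\alpha)$ and $\zeta\in I(\gamma,\delta)$.
\item[(ii)] The arcs of $t$ from a $\zeta$-cell $C$ to a $\zeta$-cell $C'$ form a biregular bipartite graph. If there is at least one such arc, then the out-neighbours in $C'$ of a subset $N\subseteq C$ make up a proportion at least $|N|/|C|$ of $C'$.
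\item[(iii)] $\sum_{\delta\in\Omega}|I(\alpha,\delta)|\le kn$.
\item[(iv)] The number of arcs of $t$ having both ends in the same $\zeta$-cell does not depend on $\zeta$.
\end{description}
\end{lemma}
\begin{proof}
In (i), the pairs $(\zeta,\alpha)$ and $(\zeta,\beta)$ lie in the same basis relation, so $(\zeta,\beta)$ extends to a triangle with the same relations as $(\zeta,\alpha,\gamma)$. In (ii), the degrees $a$ on $C$ and $a'$ on $C'$ are intersection numbers and $a|C|=a'|C'|$. If $N'$ is the set of out-neighbours of $N$ in $C'$, then $a|N|\le a'|N'|$. The sum in (iii) equals $\sum_\zeta k_{r(\zeta,\alpha)}$, and the number in (iv) equals $\sum_r k_rc_{rt}^r$.
\end{proof}

\section{Schemes with small indistinguishing number}
The following criterion is due to Ponomarenko~\cite{Pon}, with a better constant, and it builds on~\cite{MP1,CP}. We include a proof to keep the paper self-contained.

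\begin{prop}\label{prop:criterion}
If $n\ge 6k^2c$, then $\X$ is Schurian and separable, and the point stabilizers in $\Aut(\X)$ have order $k$.
\end{prop}
\begin{proof}
Let $s\mapsto s'$ be a bijection from $S$ to the basis relations of a scheme on $\Omega'$, preserving the intersection numbers. It preserves the diagonal, transposition and valencies, and so $|\Omega'|=n$. Fix $\alpha\in\Omega$ and $\alpha'\in\Omega'$. A \emph{lift} of $\beta\in\Omega$ is a point $\beta'\in\Omega'$ with $r(\alpha',\beta')=r(\alpha,\beta)'$. Lifts $\beta'$ of $\beta$ and $\gamma'$ of $\gamma$ are \emph{compatible} if $r(\beta',\gamma')=r(\beta,\gamma)'$. We shall extend any given lift $\beta_0'$ of any point $\beta_0$ to a family of pairwise compatible lifts of all the points.

Let $\mu'$ be a lift of $\mu$. The number of lifts of $\beta$ compatible with $\mu'$ is the number of points lying in both the $\alpha$-cell and the $\mu$-cell of $\beta$. This number is positive, and we say that $\mu$ \emph{determines} $\beta$ when it is $1$. If $\mu$ does not determine $\beta$, then $\mu\in I(\beta,\beta_1)$ for some $\beta_1\ne\beta$ in the $\alpha$-cell of $\beta$. Hence
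\begin{equation}\label{eq:det}
\text{every point is determined by all but at most $(k-1)c$ points.}
\end{equation}
Let $\Omega_0$ be the union of the $\alpha$-cells of size $k$. Suppose that $\mu\in\Omega_0$ and that $\beta$ determines $\mu$. Counting the arcs of $r(\mu,\beta)$ from the $\alpha$-cell of $\mu$ to the $\alpha$-cell of $\beta$, we get $ka=k_{r(\alpha,\beta)}\le k$, where $a\ge 1$ is the degree on the first cell. So $\beta\in\Omega_0$ and $a=1$, that is, $\mu$ determines $\beta$. By~\eqref{eq:det},
\begin{equation}\label{eq:max}
|\Omega\setminus\Omega_0|\le (k-1)c,\text{ and every point of $\Omega_0$ determines all but at most $(k-1)c$ points.}
\end{equation}

Call $\mu$ a \emph{witness} for $(\beta,\gamma)$ if $r(\beta,\gamma)$ is the only basis relation contained in both
$$R:=r(\beta,\alpha)\circ r(\alpha,\gamma)\quad\text{and}\quad r(\beta,\mu)\circ r(\mu,\gamma).$$
Suppose that $t\ne r(\beta,\gamma)$ is contained in both. Then there is a point $\gamma_1$ with $r(\beta,\gamma_1)=t$ and $r(\mu,\gamma_1)=r(\mu,\gamma)$. Thus $\gamma_1\in\beta R\setminus\{\gamma\}$ and $\mu\in I(\gamma,\gamma_1)$. As $|\beta R|\le k^2$, we obtain
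\begin{equation}\label{eq:wit}
\text{all but at most $(k^2-1)c$ points are witnesses for a given pair.}
\end{equation}

Let $\beta'$ and $\gamma'$ be lifts of $\beta$ and $\gamma$, both compatible with a lift $\mu'$ of $\mu$. We claim that $\beta'$ and $\gamma'$ are compatible in each of the following cases:
\begin{description}
\item[(a)] $\mu$ is a witness for $(\beta,\gamma)$;
\item[(b)] $\mu$ determines $\beta$, and $\gamma$ is a witness for $(\mu,\beta)$.
\end{description}
In case (a), the triangles through $\alpha'$ and through $\mu'$ leave $r(\beta,\gamma)'$ as the only possibility for $r(\beta',\gamma')$. In case (b), let $\beta''$ be a lift of $\beta$ compatible with $\gamma'$. By (a), with $\gamma$ as the witness, $\beta''$ is compatible with $\mu'$. Since $\mu$ determines $\beta$, we get $\beta''=\beta'$. This proves the claim.

By~\eqref{eq:det} and~\eqref{eq:max}, we may choose $\mu\in\Omega_0$ determining $\beta_0$. Let $\mu'$ be a lift of $\mu$ compatible with $\beta_0'$, and let $\Delta$ be the set of points determined by $\mu$. Then $\mu,\beta_0\in\Delta$ and $|\Omega\setminus\Delta|\le (k-1)c$. For $\beta\in\Delta$, put $\nu(\beta):=\mu$ and let $\beta^x$ be the unique lift of $\beta$ compatible with $\mu'$. For $\beta\notin\Delta$, choose $\nu(\beta)\in\Delta$ determining $\beta$ and let $\beta^x$ be the unique lift of $\beta$ compatible with $\nu(\beta)^x$. Observe that $\alpha^x=\alpha'$, $\mu^x=\mu'$ and $\beta_0^x=\beta_0'$.

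Let $\beta_1,\beta_2\in\Omega$ and write $\nu_i:=\nu(\beta_i)$. Since $(k-1)c+5(k^2-1)c<n$, by~\eqref{eq:wit} some $\gamma\in\Delta$ is a witness for all five pairs
$$(\mu,\nu_1),\quad(\mu,\nu_2),\quad(\nu_1,\beta_1),\quad(\nu_2,\beta_2),\quad(\beta_1,\beta_2).$$
By (b), $\gamma^x$ is compatible with $\nu_i^x$. By (b) again, with $\nu_i$ in place of $\mu$, it is compatible with $\beta_i^x$. Now (a) shows that $\beta_1^x$ and $\beta_2^x$ are compatible. So $x$ maps each $s\in S$ into $s'$. In particular, $x$ is injective and hence bijective. This proves that $\X$ is separable.

Taking the second scheme to be $\X$ and $s'=s$, we see that $\Aut(\X)$ is transitive on each basis relation, so $\X$ is Schurian. An automorphism fixing $\alpha$ and $\mu$ fixes $\Delta$ pointwise, and then fixes every $\beta$ because $\nu(\beta)$ determines $\beta$. The orbit of $\mu$ under the stabilizer of $\alpha$ has size $k$, so this stabilizer has order $k$.
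\end{proof}

\section{Primitive schemes}
The next lemma says that a shortest path can rarely take a step inside a cell. It holds in every scheme.

\begin{lemma}\label{lemma:geodesic}
Let $R$ be a union of basis relations and let $\alpha_0,\alpha_1,\ldots,\alpha_D$ be a shortest directed path from $\alpha_0$ to $\alpha_D$ in the digraph $R$. Then every point of $\Omega$ lies in at most $k-1$ of the sets $I(\alpha_i,\alpha_{i+1})$. In particular,
$$\sum_{i=0}^{D-1}|I(\alpha_i,\alpha_{i+1})|\le (k-1)n.$$
\end{lemma}
\begin{proof}
Fix $\zeta\in\Omega$. Let $C_i$ be the $\zeta$-cell containing $\alpha_i$, and let $N_i$ be the set of points of $C_i$ which can be reached from $\alpha_0$ by a directed path of length at most $i$. Put $p_i:=|N_i|/|C_i|$. Then $p_0\ge 1/k$ and $p_D\le 1$.

The basis relation $r(\alpha_i,\alpha_{i+1})$ is contained in $R$ and has an arc from $C_i$ to $C_{i+1}$. All the out-neighbours of $N_i$ in $C_{i+1}$ with respect to this relation lie in $N_{i+1}$. Hence $p_{i+1}\ge p_i$, by Lemma~\ref{lemma:basic}~(ii).

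Suppose now that $\zeta\in I(\alpha_i,\alpha_{i+1})$, that is, $C_i=C_{i+1}$. Then $N_i\subseteq N_{i+1}$. Moreover $\alpha_{i+1}\in N_{i+1}\setminus N_i$, because the path is shortest. Therefore $p_{i+1}\ge p_i+1/k$, and this can happen for at most $k-1$ values of $i$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thrm:primitive}$]
By Proposition~\ref{prop:criterion}, it suffices to show that $n\ge 6k^2c$. Suppose that $c>n/(6k^2)$. Then $c>0$ and hence $k\ge 2$. Choose $\alpha\ne\beta$ with $|I(\alpha,\beta)|=c$ and let $s:=r(\alpha,\beta)$. The digraph $s$ is strongly connected; let $D$ be its directed diameter. Lemma~\ref{lemma:geodesic} gives $Dc\le(k-1)n$, so $D<6k^2(k-1)$. It follows that
$$n\le 1+k+\cdots+k^D<k^{D+1}\le k^{6k^3},$$
a contradiction.
\end{proof}

The hypothesis on the largest valency can be replaced by one on the average valency.

\begin{cor}
For each $\varepsilon\in(0,1]$, only finitely many non-Schurian primitive schemes satisfy $|S|\ge\varepsilon n$.
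\end{cor}
\begin{proof}
Let $R$ be the union of the basis relations of valency at most $2/\varepsilon$. Fewer than $\varepsilon n/2$ basis relations are left out, so $|\alpha R|\ge\varepsilon n/2$ for every $\alpha$. If $n>2/\varepsilon$, then the symmetric and reflexive relation $R$ is connected. Along a shortest path $\alpha_0,\alpha_1,\ldots$ the sets $\alpha_{3i}R$ are disjoint, so $R$ has diameter less than $6/\varepsilon$. Thus every basis relation lies in a composition of fewer than $6/\varepsilon$ basis relations of valency at most $2/\varepsilon$. Hence $k\le(2/\varepsilon)^{6/\varepsilon}$, and Theorem~\ref{thrm:primitive} applies.
\end{proof}

\section{Imprimitive schemes}
In this section we prove Theorem~\ref{thrm:general}. Lemma~\ref{lemma:geodesic} shows that the pairs with $|I(\alpha,\beta)|$ large generate a block system with small classes. However, passing to a quotient can increase the valencies, and so the threshold must be chosen with care.

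Define numbers, depending only on $k$, by
$$\varepsilon_0:=1,\qquad b_i:=(k/\varepsilon_i)^{k/\varepsilon_i},\qquad\varepsilon_{i+1}:=\frac{\varepsilon_i}{6k^2b_i}.$$
Let $F_i$ be the set of pairs $(\alpha,\beta)$ with $|I(\alpha,\beta)|\ge\varepsilon_in$. This is a symmetric and reflexive union of basis relations. Its transitive closure $E_i$ is therefore a block system, and $E_0\subseteq E_1\subseteq\cdots$.

\begin{lemma}\label{lemma:blocks}
Let $i\ge 0$.
\begin{description}
\item[(i)] The classes of $E_i$ have size at most $b_i$.
\item[(ii)] For every $u\in S$, we have $u\circ E_i\subseteq E_{i+1}\circ u$ and $E_i\circ u\subseteq u\circ E_{i+1}$.
\item[(iii)] If $(\alpha,\beta)\notin E_{i+1}$, then $\bigcup_{\beta_1\in\beta E_i}I(\alpha,\beta_1)$ has at most $n/(6k^2)$ points.
\end{description}
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:basic}~(iii), $|\alpha F_i|\le k/\varepsilon_i$. By Lemma~\ref{lemma:geodesic}, shortest paths in $F_i$ have length less than $k/\varepsilon_i$. As $F_i$ is reflexive, (i) follows.

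Let $(\gamma,\alpha)\in u$ and $(\alpha,\beta)\in F_i$. By Lemma~\ref{lemma:basic}~(i), $I(\alpha,\beta)$ is covered by the sets $I(\gamma,\delta)$ with $(\delta,\beta)\in u$. There are at most $k$ such points $\delta$, so one of them satisfies $|I(\gamma,\delta)|\ge\varepsilon_in/k\ge\varepsilon_{i+1}n$. Thus $u\circ F_i\subseteq E_{i+1}\circ u$. Iterating, we obtain the first inclusion in (ii). The second is the transpose of the first, applied to $u^*$.

In (iii), no pair $(\alpha,\beta_1)$ lies in $E_{i+1}$, so $|I(\alpha,\beta_1)|<\varepsilon_{i+1}n$. By (i), the union has at most $b_i\varepsilon_{i+1}n\le n/(6k^2)$ points.
\end{proof}

\begin{lemma}\label{lemma:stable}
There is an index $i<8k$ with $E_i=E_{i+1}$.
\end{lemma}
\begin{proof}
Let $w_in$ be the number of pairs in $E_i$ having both points in the same $\zeta$-cell. By Lemma~\ref{lemma:basic}~(iv), $w_i$ does not depend on $\zeta$, and clearly $1\le w_i\le k$. We claim that
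\begin{equation}\label{eq:increment}
E_{i+2}\ne E_{i+3}\quad\text{implies}\quad w_{i+4}\ge w_i+2/3.
\end{equation}
If the lemma were false, then~\eqref{eq:increment} for $i=0,4,\ldots,8k-4$ would give $w_{8k}>k$, a contradiction.

To prove~\eqref{eq:increment}, choose $(\alpha,\beta)\in F_{i+3}\setminus E_{i+2}$ and set $I:=I(\alpha,\beta)$. For each $(\zeta,\gamma)\in I\times\Omega$, use Lemma~\ref{lemma:basic}~(i) to choose a point $\delta=\delta(\zeta,\gamma)$ with
$$r(\delta,\beta)=r(\gamma,\alpha)\quad\text{and}\quad\zeta\in I(\gamma,\delta).$$

For a fixed $\gamma$, the point $\delta$ takes at most $k$ values. Each value with $(\gamma,\delta)\notin E_{i+4}$ occurs for fewer than $\varepsilon_{i+4}n$ points $\zeta$. Since $k\varepsilon_{i+4}n\le\varepsilon_{i+3}n/6\le|I|/6$, we have $(\gamma,\delta)\notin E_{i+4}$ for at most one sixth of the pairs $(\zeta,\gamma)$.

Suppose next that $(\gamma,\delta)\in E_i$ and write $u:=r(\gamma,\alpha)$. Then $(\gamma,\beta)\in E_i\circ u\subseteq u\circ E_{i+1}$, by Lemma~\ref{lemma:blocks}~(ii). So $r(\gamma,\beta_1)=u$ for some $\beta_1\in\beta E_{i+1}$, that is, $\gamma\in I(\alpha,\beta_1)$. As $(\alpha,\beta)\notin E_{i+2}$, Lemma~\ref{lemma:blocks}~(iii) confines $\gamma$ to a set of at most $n/6$ points which does not depend on $\zeta$. Hence $(\gamma,\delta)\in E_i$ for at most one sixth of the pairs $(\zeta,\gamma)$.

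It follows that, for some $\zeta\in I$, at least $2n/3$ points $\gamma$ satisfy $(\gamma,\delta)\in E_{i+4}\setminus E_i$. Since $\gamma$ and $\delta$ lie in the same $\zeta$-cell, this proves~\eqref{eq:increment}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thrm:general}$]
Let $E:=E_i=E_{i+1}$ be as in Lemma~\ref{lemma:stable}. Its classes have size at most $h(k):=b_{8k}$. The basis relations of the quotient scheme are the sets
$$\bar u:=\{(\alpha E,\beta E)\mid(\alpha,\beta)\in u\},\qquad u\in S.$$
By Lemma~\ref{lemma:blocks}~(ii), $E\circ u\circ E=u\circ E$. So $(\zeta E,\beta E)\in\bar u$ if and only if $\zeta u$ meets $\beta E$. In particular, the valencies of the quotient are at most $k$.

Let $\alpha E\ne\beta E$ and suppose that $(\zeta E,\alpha E)$ and $(\zeta E,\beta E)$ lie in the same basis relation of the quotient. Applying the previous paragraph with $u:=r(\zeta,\alpha)$, we see that $\zeta\in I(\alpha,\beta_1)$ for some $\beta_1\in\beta E$. By Lemma~\ref{lemma:blocks}~(iii), this holds for a proportion at most $1/(6k^2)$ of the points $\zeta$, and hence of the classes $\zeta E$. Thus the quotient satisfies the hypothesis of Proposition~\ref{prop:criterion}, and the theorem follows.
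\end{proof}

\section{Primitive schemes with a small multiplicity}
We first fix some notation. Let $A_s$ be the adjacency matrix of $s\in S$ and let $\A$ be the complex span of these matrices. It consists of the matrices which are constant on each basis relation, and it is an algebra closed under conjugate transposition. For an irreducible representation $\psi$ of $\A$, let $e_\psi$ be its degree and $m_\psi$ its multiplicity in $\mathbb{C}^\Omega$. A matrix in $\A$ is determined by any one of its columns, so the regular module embeds in $\mathbb{C}^\Omega$. Therefore
\begin{equation}\label{eq:rank}
e_\psi\le m_\psi,\qquad\text{and}\qquad\rank Q=\sum_\psi m_\psi\rank\psi(Q)\quad\text{for every }Q\in\A.
\end{equation}

\begin{proof}[Proof of Theorem~$\ref{thrm:mult}$]
Let $\chi$ be non-principal with $m_\chi=m$. Choose a Hermitian idempotent $P\in\A$ such that $\chi(P)$ has rank one and $\psi(P)=0$ for $\psi\ne\chi$. Then $P$ has rank $m$, so it is the Gram matrix of vectors $\varphi(\alpha)$, $\alpha\in\Omega$, spanning $\mathbb{C}^m$. The inner product $\langle\varphi(\alpha),\varphi(\beta)\rangle$ depends only on $r(\alpha,\beta)$. Hence the fibres of $\varphi$ form a block system. The map $\varphi$ is not constant because $\chi$ is non-principal, so it is injective.

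We start with the sphere packing argument familiar from~\cite{Godsil,BB}. Let $\rho$ be the least distance between two of the vectors and let $s$ be a basis relation attaining it. Fix $\alpha\in\Omega$. The open balls of radius $\rho/2$ centred at $\varphi(\alpha)$ and at the points of $\varphi(\alpha s)$ are disjoint, and they lie in a ball of radius $3\rho/2$ in $\mathbb{R}^{2m}$. Thus $k_s+1\le 9^m$. Let $B$ be the set of points reachable from $\alpha$ in the digraph $s$ in fewer than $m^2$ steps. Then $B$ is a union of $\alpha$-cells and $|B|\le 9^{m^3}$.

We claim that $\varphi(B)$ spans $\mathbb{C}^m$. Let $Q\in\A$ be the matrix with entries $|P(\beta,\gamma)|^2$. It is the Gram matrix of the vectors $\varphi(\beta)\otimes\overline{\varphi(\beta)}$. So $\rank Q\le m^2$ and, for each $v\in\mathbb{C}^m$, the function
$$\theta_v:\beta\mapsto|\langle\varphi(\beta),v\rangle|^2=\langle\varphi(\beta)\otimes\overline{\varphi(\beta)},\,v\otimes\overline{v}\rangle$$
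lies in the column space of $Q$. Let $\pi$ be the product of the characteristic polynomials of the matrices $\psi(A_s)$, over those $\psi$ with $\psi(Q)\ne 0$. By~\eqref{eq:rank}, $\deg\pi\le\rank Q\le m^2$. Moreover $\pi(A_s)Q=0$, since this matrix vanishes in every irreducible representation. Therefore $\pi(A_s)\theta_v=0$, and the sequence
$$a_j:=(A_s^j\theta_v)(\alpha),\qquad j\ge 0,$$
satisfies a monic linear recurrence of order at most $m^2$. Here $a_j$ is the sum of the values of $\theta_v$ at the ends of the directed walks of length $j$ starting from $\alpha$. If $v$ is orthogonal to $\varphi(B)$, then $a_j=0$ for $j<m^2$, and hence for all $j$. As $\theta_v\ge 0$ and $s$ is strongly connected, we get $\theta_v=0$ and $v=0$. This proves the claim.

Choose $\delta_1,\ldots,\delta_m\in B$ whose images form a basis of $\mathbb{C}^m$. Let $\beta\in\Omega$ and let $\gamma$ lie in the $\alpha$-cell of $\beta$. By Lemma~\ref{lemma:basic}~(i), for each $i$ there is $\delta$ in the $\alpha$-cell of $\delta_i$, and hence in $B$, with $r(\delta,\beta)=r(\delta_i,\gamma)$. So each $\langle\varphi(\delta_i),\varphi(\gamma)\rangle$ belongs to the set $\{\langle\varphi(\delta),\varphi(\beta)\rangle\mid\delta\in B\}$. These $m$ inner products determine $\gamma$. Hence every $\alpha$-cell has at most $|B|^m$ points, and $k\le 9^{m^4}$.

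By Jordan's theorem, there is an integer $J(m)$ such that every finite subgroup of $\mathrm{GL}_m(\mathbb{C})$ has an abelian normal subgroup of index at most $J(m)$. Discarding finitely many schemes, we may assume that $n>J(m)$ and $n>k^{6k^3}$. By Theorem~\ref{thrm:primitive}, the group $G:=\Aut(\X)$ is primitive and $\A$ is its centralizer algebra. So the column space $U$ of $P$ is an irreducible $G$-module of dimension $m$. It is faithful, because the functions in $U$ separate the points of $\Omega$. As $|G|>J(m)$, the group $G$ has a non-trivial abelian normal subgroup. Therefore $G=V\rtimes H$, with $V\cong\mathbb{F}_p^a$ regular and $H$ acting faithfully and irreducibly on $V$.

Identify $\Omega$ with $V$. Then $U$ is spanned by a single $H$-orbit $\mathcal{O}$ of $m$ non-trivial linear characters of $V$. By irreducibility, $\mathcal{O}$ generates the character group of $V$. Hence $a\le m$, and $H$ acts faithfully and transitively on $\mathcal{O}$.

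Finally, suppose that all the basis relations are symmetric. Then $P$ is real, so $\mathcal{O}$ is closed under complex conjugation. If $m$ is odd, then $\mathcal{O}$ contains a real character. This forces $p=2$ and $n\le 2^m$.
\end{proof}

\section{Examples}
We finish with three examples on the scope of the theorems.

\begin{example}\label{ex:product}{\rm
The Shrikhande graph, its complement and the diagonal form a primitive scheme $\mathcal{Y}$ of degree $16$, with valencies $6$, $9$ and $1$. Its automorphism group has four orbitals, so $\mathcal{Y}$ is not Schurian. Thus Theorem~\ref{thrm:primitive} needs some lower bound on $n$.

Let $\X$ be the direct product of $\mathcal{Y}$ with the scheme of a regular permutation group of arbitrarily large degree. Its largest valency is $9$, and it has a block system whose classes are copies of $\mathcal{Y}$. If $\X$ were Schurian, then the stabilizer of a class would be transitive on each basis relation of $\mathcal{Y}$, which is impossible. So primitivity cannot be dropped from Theorem~\ref{thrm:primitive}, and the quotient cannot be dropped from Theorem~\ref{thrm:general}.}
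\end{example}

\begin{example}{\rm
Let $p\equiv 1\pmod m$ be a prime. The scheme of the group $\mathbb{F}_p\rtimes C_m$ is primitive, and all its non-principal multiplicities equal $m$. It is symmetric when $m$ is even. By Dirichlet's theorem, the affine schemes in Theorem~\ref{thrm:mult} are therefore infinite in number for every $m$, and the parity condition in its last assertion is necessary.}
\end{example}

\begin{example}{\rm
Let $a\ge 2$, put $k:=2^aa$ and choose a prime $p$ with $k^2<p<2k^2$. Let $H:=C_2\wr C_a$ act on $\mathbb{F}_p^a$ by sign changes and cyclic shifts. This action is irreducible and the vector $(1,2,\ldots,a)$ has trivial stabilizer. So the scheme of $\mathbb{F}_p^a\rtimes H$ is primitive, with largest valency $k$ and degree $n=p^a>k^{\log_2k}$.

The points $(1,0,\ldots,0)$ and $(-1,0,\ldots,0)$ are interchanged by an element of $H$ fixing a hyperplane pointwise. Hence $c\ge n/p>n/(2k^2)$, and the hypothesis of Proposition~\ref{prop:criterion} fails. Our method therefore cannot replace $k^{6k^3}$ in Theorem~\ref{thrm:primitive} by a polynomial in $k$. We do not know whether the theorem itself holds with a polynomial bound.}
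\end{example}

\end{document}
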